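\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem*{coro*}{Corollary}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\Qpb}{\overline{\Q}_p}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\red}{red}
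\DeclareMathOperator{\ad}{ad}

\title{$p$-adic equidistribution of Hecke eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the cusp forms of a fixed weight and of level $Np^n$. The distribution of their Hecke eigenvalues on the real line, as $n\to\infty$, was found by Serre. We determine how the same eigenvalues are distributed $p$-adically.

The eigenforms are points of the Berkovich spectrum of the $p$-adic Hecke algebra. We prove that they equidistribute towards a rational combination of Dirac masses at its finitely many Shilov points. For all primes $\ell$ outside a set of density zero, the eigenvalues of $T_\ell$ equidistribute towards the Gauss point of the unit disc. For every $\ell\nmid Np$, a positive proportion of them have degree $\gg p^{n/2}/n$ over $\Q_p$.

The proof plays an estimate for modules over the Iwasawa algebra of $\mathrm{PGL}_2(\Z_p)$ against an archimedean bound for the discriminants of Hecke algebras.
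\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of the main results}

The statistics of Hecke eigenvalues in large spaces of modular forms have been studied mostly at the archimedean place. Fix a prime $p$, an integer $N\geq1$ prime to $p$ and an even integer $k\geq2$, and let
$$S_n:=S_k(\Gamma_0(Np^n)).$$
For a prime $\ell\nmid Np$, Serre \cite{Ser} proved that the normalised eigenvalues of $T_\ell$ on $S_n$ equidistribute in $[-2,2]$ for the Plancherel measure; see also \cite{CDF} for growing weight. He deduced that their degrees over $\Q$ are unbounded.

On the $p$-adic side, the eigenforms are points of the spectrum of a $p$-adic Hecke algebra, which under standard hypotheses is a Galois deformation ring. They are Zariski dense there, and so are various subfamilies \cite{EP}. Density says little about where most of the points lie. They might stay in an affinoid subdomain, or cluster around a hypersurface.

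We show here that neither happens, and that the $p$-adic counterpart of Serre's problem has a simple answer. The limit distribution exists, and it is concentrated at finitely many points of a Berkovich space.

\subsection{Eigenforms as points of a Berkovich space}

Fix embeddings of $\overline{\Q}$ in $\C$ and in $\Qpb$, and let $v$ be the valuation of $\Qpb$ with $v(p)=1$. Let $\cH$ be the polynomial ring over $\Z$ in the $T_\ell$, $\ell\nmid Np$. Let $\T_n$ be the tensor product of $\Z_p$ with the image of $\cH$ in $\mathrm{End}\,M_k(\Gamma_0(Np^n))$, and put
$$\T:=\varprojlim_n\T_n.$$
This ring is reduced and $\Z_p$-flat. It is a finite product of complete Noetherian local rings with finite residue fields (see \cite{Em}).

Let $\X$ be the Berkovich spectrum \cite{Ber} of $\T[1/p]$ for the $p$-adic norm. A point $x\in\X$ is a real valuation $v_x\colon\T\to[0,\infty]$, possibly infinite on a nonzero prime ideal, with $v_x(p)=1$. The topology is the weakest one making all the functions $x\mapsto v_x(a)$ continuous. It is compact and Hausdorff. The \emph{reduction} of $x$ is the prime ideal
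$$\red(x):=\{a\in\T: v_x(a)>0\}.$$

The normalisation of $\T$ has finitely many primes of height one containing $p$. Each defines a discrete valuation, hence a point of $\X$. These are the \emph{Shilov points}. For example, a local factor of $\T$ of the form $W(\F)[[X,Y]]$, as arises from an unobstructed deformation problem \cite{Wes}, has one Shilov point, its Gauss valuation.

An $\cH$-eigenform $f\in M_k(\Gamma_0(Np^n))$ has an \emph{eigensystem} $\lm_f\colon\T\to\Qpb$. It defines a point $x_f:=v\circ\lm_f$ of $\X$. We write $a_\ell(f):=\lm_f(T_\ell)$. For $n$ large, we consider the probability measure
$$\mu_n:=\frac{1}{\dim S_n}\sum_f\delta_{x_f},$$
where $f$ runs over a basis of eigenforms of $S_n$. All proportions of forms refer to this measure.

\subsection{The main theorem}

\begin{theoA}\label{thmA}
The measures $\mu_n$ converge weakly on $\X$. Their limit is
$$\mu=\sum_\zeta w_\zeta\,\delta_\zeta,$$
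where $\zeta$ runs over the Shilov points and the $w_\zeta$ are non-negative rational numbers. Every local factor of $\T$ has a Shilov point with $w_\zeta>0$.
\end{theoA}

There is no hypothesis on $p$ or on the residual Galois representations. In the example above, the theorem says that the forms of the given congruence class converge in distribution to the Gauss point of the bidisc.

The operator $T_\ell$ defines a map from $\X$ to the Berkovich unit disc over $\Q_p$. Let $\gamma_\ell$ be the mass that the image of $\mu$ gives to the Gauss point.

\begin{coro*}
Let $\ell$ run over the primes not dividing $Np$.
\begin{enumerate}
\item Outside a set of primes of density zero we have $\gamma_\ell=1$; that is, the $a_\ell(f)$ equidistribute towards the Gauss point.
\item For every $\ell$ we have $\gamma_\ell>0$.
\item For every $\ell$ and $\varepsilon>0$ there is a $c>0$ such that, for all large $n$, the ramification index of $\Q_p(a_\ell(f))/\Q_p$ is at least $c\,p^{n/2}/n$ for a proportion at least $\gamma_\ell-\varepsilon$ of the eigenforms $f\in S_n$.
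\end{enumerate}
\end{coro*}

Take $k=2$. By the Eichler--Shimura relation, for every $\ell\nmid Np$ a positive proportion of the dimension of $J_0(Np^n)_{\F_\ell}$ is then carried by $\F_\ell$-simple factors of dimension $\gg p^{n/2}/n$.

\subsection{Idea of proof, valuation formula, and plan of the paper}

For an ideal $I\subset\T$ containing a power of $p$, put $v_x(I):=\min_{a\in I}v_x(a)$. This is a continuous function on $\X$. The main step is to compute its average over eigenforms.

\begin{theoA}\label{thmB}
There is an integer $e\geq1$, depending only on $p$, $N$ and $k$, with the following properties.
\begin{enumerate}
\item For every ideal $I\subset\T$ containing a power of $p$, there is a number $c(I)\in\frac1e\Z$ such that
$$\int_\X v_x(I)\,d\mu_n(x)=c(I)+O_I\big(n^{1/2}p^{-n/4}\big).$$
\item For $a\in\T$ put $\nu(a):=\lim_{r\to\infty}c((p,a^r))$. Uniformly in $0<t\leq1$,
$$\mu_n\{x:v_x(a)\geq t\}\leq\nu(a)+O_a\big((n/t)^{1/2}p^{-n/4}\big).$$
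\item If $\inf_f v(\lm_f(a))=0$, where $f$ runs over the eigenforms of all the spaces $M_k(\Gamma_0(Np^n))$, then $\nu(a)<1$.
\end{enumerate}
\end{theoA}

The bound on the denominators of the $c(I)$ forces the limit measure to have finite support. In \S\ref{sec2} we deduce Theorem \ref{thmA} and its corollary from Theorem \ref{thmB} and one further proposition.

Here is the idea behind Theorem \ref{thmB}. The Hecke algebra acts on completed cohomology, a finitely generated module over $\Z_p[[\mathrm{PGL}_2(\Z_p)]]$. Suppose that $a\in\T$ is injective on this module modulo $p$. Iwasawa theory then shows that, on a lattice in the cohomology of principal level $p^m$, all but a fraction $O(p^{-m})$ of the elementary divisors of $a$ are units. This alone gives no upper bound for the valuations of eigenvalues, as a nilpotent Jordan block shows. It does imply that most elementary divisors of $a^r$ are still units as long as $r=o(p^m)$.

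The missing input is archimedean. The discriminant of the Hecke algebra is a nonzero integer of controlled size. So the lattice is at average distance $O(m)$ from one that splits according to eigensystems. Taking $r$ much larger than $m$ and much smaller than $p^m$ makes both errors negligible.

The lattices are studied in \S\ref{sec3} and the computation is carried out in \S\ref{sec4}. The Appendix contains the estimate for Iwasawa modules.

\subsubsection{Related work and open questions}

Completed cohomology is due to Emerton. The estimate in the Appendix is a variant of a theorem of Harris \cite{Har}; see also \cite{BLLS}. Calegari and Emerton \cite{CE} used Harris's theorem to bound automorphic multiplicities. The bound for the index of a Hecke algebra through Hadamard's inequality follows Murty and Pasten \cite{MP}. What is new is the use of the two together to pass from elementary divisors to eigenvalues.

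Serre's theorem on degrees was made quantitative in \cite{Roy,MS}; see also \cite{BPR}. The lower bounds known to us for the degree of the eigenvalues of one fixed $T_\ell$, or for the simple factors of modular Jacobians over a fixed $\F_\ell$, grow at most like a power of the logarithm of the level. In levels $Np^n$ the corollary gives the square root of the level, up to a logarithm. The field generated by \emph{all} the eigenvalues of a newform of such a level was already known to contain a large real cyclotomic field \cite{Bru}.

We do not decide whether every Shilov point has positive weight, or whether $\gamma_\ell=1$ for every $\ell$.

\section{Reduction to sums of valuations}\label{sec2}

\subsection{Measures and points on $\X$}

\begin{lemm}\label{finite}
Let $(\mu_n)$ be any sequence of probability measures on $\X$. Suppose that, for every ideal $I$ containing a power of $p$, the integrals $\int v_x(I)\,d\mu_n$ converge to an element of $\frac1e\Z$. Then $\mu_n$ converges weakly to a measure supported on at most $e$ points, whose masses lie in $\frac1e\Z$.
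\end{lemm}

\begin{proof}
The functions $v_x(I)-v_x(J)$ form a group $\mathcal G$, which contains $1=v_x((p))$. It is stable under minima, hence under maxima, because
$$\min\big(v_x(I)-v_x(J),\,v_x(I')-v_x(J')\big)=v_x(IJ'+I'J)-v_x(JJ').$$
The ideals $(a,p^s)$ show that it separates points. By the lattice form of the Stone--Weierstrass theorem, $\Q\mathcal G$ is dense in $C(\X,\R)$. Hence $\mu_n$ converges to a probability measure $\mu$, and $\int\phi\,d\mu\in\frac1e\Z$ for all $\phi\in\mathcal G$.

Let $x_1,\dots,x_r$ be distinct points of the support of $\mu$, with disjoint open neighbourhoods $U_i$. By density there are $\phi_i\in\mathcal G$ with $\phi_i(x_i)\geq1$ and $\phi_i\leq0$ outside $U_i$. Put $\psi_i:=\min(1,\max(0,\phi_i))\in\mathcal G$. Its integral is positive, hence at least $1/e$. Since $\sum\psi_i\leq1$, we get $r\leq e$. When the $x_i$ exhaust the support, $\mu(\{x_i\})=\int\psi_i\,d\mu$.
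\end{proof}

Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$. It has a continuous two-dimensional determinant with values in $\T$, in the sense of \cite{Che}. The trace of a Frobenius at $\ell$ is $T_\ell$, and its determinant is $\ell^{k-1}$. The traces generate $\T$ topologically.

\begin{lemm}\label{dim3}
Let $f\in S_n$ be an eigenform without complex multiplication, and let $\fp\subset\ker\lm_f$ be a minimal prime of $\T$. Then $\dim\T/\fp\leq3$.
\end{lemm}

\begin{proof}
The Galois representation $\rho$ of $f$ is absolutely irreducible. So the completed local ring of $\T[1/p]$ at $\lm_f$ is a quotient of the deformation ring of $\rho$ with fixed determinant. As $\T$ is catenary, it suffices to show that $\dim H^1(G_S,\ad^0\rho)\leq2$.

Newton and Thorne \cite{NT} proved that $H^1_f(\Q,\ad^0\rho)=0$ for every non-CM newform of weight at least two. The local components of $f$ are generic, so $H^0(\Q_w,\ad^0\rho(1))=0$ for each prime $w$ by local--global compatibility. By local duality and the Euler characteristic formula, $H^1(\Q_w,\ad^0\rho)/H^1_f$ is then zero for $w\neq p$, and has dimension $3-1=2$ for $w=p$.
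\end{proof}

Fix a power $q$ of $p$ such that every residue field of $\T$ at a maximal ideal embeds in $\F_q$, and put
$$b_\ell:=T_\ell^{\,q}-T_\ell.$$
This element lies in the Jacobson radical $\fr$ of $\T$. If $\fq\ni p$ is a prime, any finite subfield of the local ring $\T/\fq$ embeds in its residue field. So $T_\ell$ is transcendental over $\F_p$ in $\T/\fq$ if and only if $b_\ell\notin\fq$.

\begin{lemm}\label{transc}
Let $\fq\ni p$ be a prime of $\T$ with $\dim\T/\fq\geq2$. The set of $\ell$ with $b_\ell\in\fq$ has density zero.
\end{lemm}

\begin{proof}
Put $R=\T/\fq$. A discrete valuation dominating $R$ gives a continuous embedding of $R$ in a complete algebraically closed valued field $F$. By \cite{Che}, the determinant comes from a continuous semisimple representation $\rho\colon G_S\to\mathrm{GL}_2(F)$. The character $\det\rho$ has values in $\F_p^\times$. Thus the identity component $H$ of the Zariski closure of the image is trivial, a maximal torus of $\mathrm{SL}_2$, or $\mathrm{SL}_2$.

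If $H$ is trivial then $R$ is finite, which is excluded. Suppose that $H$ is a torus. Over a field $E$ with $[E:\Q]\leq2$ we have $\rho=\psi\oplus\psi^{-1}\det\rho$. If $E\neq\Q$, conjugation exchanges the two characters and $\rho$ is induced from $\psi$. By class field theory, the image of $\psi$ is in both cases the product of a finite group and of $\Z_p^r$ with $r\leq1$. The closed subring $B\subset F$ that it generates therefore has dimension at most one. It contains $R$, and it is finite over $R$ because the values of $\psi$ are integral over $R$. This contradicts $\dim R\geq2$. Hence $H=\mathrm{SL}_2$.

Let $Y\subset\mathrm{GL}_2$ be defined by $\mathrm{tr}^q=\mathrm{tr}$. Suppose that the closed set $\rho^{-1}(Y)$ has positive Haar measure. Choose an irreducible closed $Y'\subset Y$ of least dimension such that $\rho^{-1}(Y')$ has positive measure. The preimages of distinct translates $\rho(\sigma)Y'$ meet in sets of measure zero, so there are finitely many such translates. Then $Y'$ is stable under $H$. This is absurd, since the trace takes infinitely many values on each coset of $\mathrm{SL}_2$. So $\rho^{-1}(Y)$ has measure zero, and we conclude by Chebotarev's theorem.
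\end{proof}

\subsection{Reduction}

Besides Theorem \ref{thmB} we need the following statement. It is proved in \S\ref{concl}.

\begin{prop}\label{centre}
Let $\fq\ni p$ be a prime of $\T$ with $\dim\T/\fq\leq1$. For every $t>0$, we have $\mu_n\{x:v_x(\fq)>t\}\to0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmA}, assuming Theorem \ref{thmB} and Proposition \ref{centre}]
By Theorem \ref{thmB}(1) and Lemma \ref{finite}, the $\mu_n$ converge to a finitely supported measure $\mu$ with rational masses. Let $\zeta$ be a point of its support and let $\fq=\red(\zeta)$. As $\fq$ is finitely generated, $v_\zeta(\fq)>0$. Proposition \ref{centre} gives $\dim\T/\fq\geq2$.

The CM forms have density zero. Indeed their CM fields belong to a finite set, and for each such field Serre's theorem \cite{Ser} applies to the condition $a_\ell(f)=0$ at an inert prime $\ell$. So, by Lemma \ref{dim3}, $\mu$ is supported on the closed set of those $x$ for which $v_x$ is infinite on some minimal prime $\fp$ with $\dim\T/\fp\leq3$.

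Take such a $\fp$ for $\zeta$. The prime $\fq/\fp$ is nonzero, as it contains $p$, and so it has height one. The prime $\{a:v_\zeta(a)=\infty\}$ lies between $\fp$ and $\fq$ and does not contain $p$, so it equals $\fp$. Thus $v_\zeta$ is a valuation of the fraction field of $\T/\fp$ dominating the one-dimensional local ring $(\T/\fp)_\fq$. Its valuation ring is then a localisation of the normalisation at a prime of height one. Hence $\zeta$ is a Shilov point.

By monotone convergence, for every $a\in\T$,
\begin{equation}\label{nu}
\nu(a)=\lim_{r\to\infty}\int\min(1,r\,v_x(a))\,d\mu=\mu\{x:v_x(a)>0\}.
\end{equation}
The last assertion of the theorem is Theorem \ref{thmB}(3) for the idempotent of a local factor.
\end{proof}

\begin{proof}[Proof of the Corollary]
A point $x$ maps to the Gauss point under $T_\ell$ exactly when $T_\ell$ is transcendental in $\T/\red(x)$, that is, when $v_x(b_\ell)=0$. So $\gamma_\ell=1-\nu(b_\ell)$ by \eqref{nu}. Part (1) follows from Lemma \ref{transc}, applied to the reductions of the finitely many points of the support of $\mu$.

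For (2), use the Eisenstein eigensystems $T_\ell\mapsto\xi+\ell^{k-1}\xi^{-1}$, where $\xi=\chi(\ell)$ and $\chi$ is a Dirichlet character of $p$-power order and conductor. The order of $\xi$ can be made arbitrarily large, so that $v(\xi-1)\to0$. The eigenvalue of $b_\ell$ is $\xi^{-q}A(\xi-1)$ for a fixed monic polynomial $A\in\Z[X]$. Its valuation tends to zero, and Theorem \ref{thmB}(3) applies.

For (3), take $t=n/(c\,p^{n/2})$ in Theorem \ref{thmB}(2). We obtain $v(\lm_f(b_\ell))<t$ for a proportion at least $\gamma_\ell-O(c^{1/2})$ of the forms. This valuation is positive since $b_\ell\in\fr$, and $\lm_f(b_\ell)\in\Q_p(a_\ell(f))$. So the ramification index of that field exceeds $1/t$.
\end{proof}

\section{Lattices in the cohomology of the modular group}\label{sec3}

We construct the lattices on which the computation will take place, and show that they almost split under the Hecke algebra. From now on, implied constants may depend on $p$, $N$ and $k$.

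\subsection{Notation}

\subsubsection{Groups and Iwasawa algebras}
Let $G=\mathrm{PGL}_2(\Z_p)$ and $K_m=\ker(G\to\mathrm{PGL}_2(\Z/p^m))$. The group $K:=K_2$ is uniform of dimension three. Put
$$g=[G:K],\qquad\Lm=\Z_p[[G]],\qquad\Omega=\F_p[[G]],\qquad\Omega_K=\F_p[[K]].$$
These rings are Noetherian. The ring $\Omega_K$ is a local domain, and its graded ring for the maximal ideal is $\F_p[X_1,X_2,X_3]$. Here $X_i$ is the class of $\sigma_i-1$, for topological generators $\sigma_i$ of $K$ \cite[Ch.~7]{DDMS}. For a finitely generated right $\Omega$-module $P$, we put
$$\rk P:=g^{-1}\rank_{\Omega_K}P\in\tfrac1g\Z.$$
We extend $\rk$ additively to finitely generated $\Lm$-modules killed by a power of $p$. Torsion in an $\Omega$-module always means $\Omega_K$-torsion.

\subsubsection{Coefficients}
Let $u$ be an indeterminate and let $\OO=\Z_p[u]_{(p)}$. This is a discrete valuation ring with uniformiser $p$ and infinite residue field $\kappa=\F_p(u)$. A subscript $\OO$ denotes $-\ot_{\Z_p}\OO$, which preserves lengths. We define $\rk$ for $\Lm_\OO$-modules in the same way. We extend $v$ to $\Qpb(u)$ by $v(\sum c_ju^j)=\min v(c_j)$, and we extend eigensystems $\OO$-linearly to $\T_\OO$.

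\subsubsection{Quotient lattices}
A \emph{quotient lattice of level $m$}, for $m\geq2$, is a $\Z_p$-torsion-free quotient $W$ of the left module $\Z_p[G/K_m]$. We denote its $\Z_p$-rank by $w$; thus $w=O(p^{3m})$. By Proposition \ref{coinv} of the Appendix, for every finitely generated right $\Lm_\OO$-module $P$ killed by a power of $p$,
\begin{equation}\label{harris}
\len_\OO(P\ot_\Lm W)=w\cdot\rk P+O_P(p^{2m}),
\end{equation}
uniformly in $m$ and $W$.

\subsection{Completed cohomology}

Let $\Gamma=\Gamma_0(N)/\{\pm1\}\subset G$ and $V=\mathrm{Sym}^{k-2}\Z_p^2$. For a left $\Lm$-module $W$, put $H(W):=H^1(\Gamma,V\ot W)$. Integral matrices of determinant prime to $p$ act on $V$ and on $W$, so $\cH$ acts on $H(W)$ by double cosets. Define
$$M:=H(\Lm).$$
This is a finitely generated right $\Lm$-module with a commuting action of $\cH$. Since $\Gamma$ is virtually free, the functor $H(-)[1/p]$ is right exact. Hence, for finitely generated $W$,
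$$H(W)[1/p]=(M\ot_\Lm W)[1/p].$$
For a quotient lattice $W$, let $L(W)$ be the quotient of $M\ot_\Lm W$ by its $\Z_p$-torsion. Put $L_m:=L(\Z_p[G/K_m])$.

If $U\subset G$ is open, $H(\Q_p[G/U])$ is the cohomology of the modular curve for $\mathrm{PGL}_2$ of level $K_0(N)U$. We use two consequences of the Eichler--Shimura isomorphism.

\begin{enumerate}
\item[(E1)] The ring $\cH$ acts semisimply on $L_m[1/p]$, and this module is defined over $\Q$. Its eigensystems occur in $M_k(\Gamma_0(Np^{2m}))$. Indeed, a generic representation of $\mathrm{PGL}_2(\Q_p)$ with a nonzero $K_m$-fixed vector has conductor dividing $p^{2m}$.
\item[(E2)] Let $U_n\subset G$ be the image of the group of matrices with upper right entry divisible by $p^{\lfloor n/2\rfloor}$ and lower left entry divisible by $p^{\lceil n/2\rceil}$. It contains $K_{\lceil n/2\rceil}$ and the diagonal torus $D$, and it is conjugate in $\mathrm{PGL}_2(\Q_p)$ to the image of $K_0(p^n)$. Put $W_n:=\Qpb[G/U_n]$, of dimension $p^{n-1}(p+1)$. The eigensystems of $M\ot_\Lm W_n$, with multiplicities, are those of $S_n\oplus M_k(\Gamma_0(Np^n))$.
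\end{enumerate}

\begin{lemm}\label{torsfree}
The module $M$ has no $p$-torsion, and $M/pM$ is torsion-free. The action of $\cH$ extends to an action of $\T$ on $M$ by $\Lm$-endomorphisms, inducing the natural action on each $L_m$.
\end{lemm}

\begin{proof}
Let $Q$ be obtained from $\Omega$ by inverting the nonzero elements of $\Omega_K$. The group $\Gamma'=\Gamma\cap K$ acts trivially on $\overline V=V/pV$, and its closure in $G$ is open. For $1\neq\gamma\in\Gamma'$, the element $\gamma-1$ is invertible in $Q$. So $H^0(\Gamma,\overline V\ot\Omega)=0$. It follows that $M$ has no $p$-torsion. Moreover $M/pM$ embeds in $H^1(\Gamma,\overline V\ot\Omega)$.

To embed the latter in the $Q$-module $H^1(\Gamma,\overline V\ot Q)$, it suffices to prove that $(Q/\Omega)^{\Gamma'}=0$. The elements $\gamma-1$ generate a closed left ideal of $\Omega_K$, of finite codimension. So an invariant element generates a finite $\Omega_K$-submodule of $Q/\Omega$. But $\mathrm{Hom}_{\Omega_K}(\F_p,Q/\Omega)$ embeds in $\mathrm{Ext}^1_{\Omega_K}(\F_p,\Omega)$. This group vanishes because $K$ is a Poincar\'e duality group of dimension three \cite{Laz}.

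It follows that $M$ is torsion-free over the Noetherian domain $\Z_p[[K]]$. It therefore embeds in a free module, and so $M\to\prod_mL_m$ is injective. The compact ring $\mathrm{End}_\Lm(M)$ is thus a closed subring of $\prod_m\mathrm{End}(L_m)$. By (E1) and (E2), the closure of the image of $\cH$ in this product is $\T$.
\end{proof}

Put $h:=\rk(M/pM)$.

\begin{lemm}\label{ranks}
Let $W$ be a quotient lattice of level $m$. Then $\rank_{\Z_p}L(W)=hw+O(p^{2m})$, and the kernel of $M\ot_\Lm W\to L(W)$ has $O(p^{2m})$ generators over $\Z_p$.
\end{lemm}

\begin{proof}
By \eqref{harris}, the minimal number of generators of $M\ot_\Lm W$ is $hw+O(p^{2m})$. It suffices to bound its rank from below by the same expression. Choose an exact sequence $0\to R\to\Lm^d\to M\to0$. It remains exact modulo $p$, so $\rk(R/pR)=d-h$. By \eqref{harris} again, $M\ot_\Lm W$ is the quotient of $W^d$ by a submodule with at most $(d-h)w+O(p^{2m})$ generators.
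\end{proof}

\subsection{Approximation by split lattices}

For a reduced finite flat $\Z_p$-algebra $A$, let $\wt A$ denote its normalisation.

\begin{lemm}\label{disc}
Let $n\geq1$, and let $Z$ be a set of eigensystems of $M_k(\Gamma_0(Np^n))$ that is stable under $\mathrm{Gal}(\overline\Q/\Q)$. Let $\T_Z$ be the image of $\T$ in $\prod_{\lm\in Z}\Qpb$. Then
$$\len(\wt\T_Z/\T_Z)=O(n|Z|).$$
\end{lemm}

\begin{proof}
The operators $T_r$ with $(r,Np)=1$ span $\cH$, and distinct characters of $\cH$ are linearly independent. So the series
$$\sum_{(r,Np)=1}\lm(T_r)e^{2\pi irz},\qquad\lm\in Z,$$
are linearly independent. They belong to $M_k(\Gamma_0(N^2p^{n+1}))$. By the valence formula, a nonzero form in that space vanishes at $\infty$ to order $O(p^n)$. Hence there are integers $r_j=O(p^n)$ such that the square matrix $A=(\lm(T_{r_j}))_{\lm,j}$ is invertible.

The Galois group permutes the rows of $A$, so $(\det A)^2$ is a nonzero rational integer. We have $|\lm(T_r)|\leq r^k$ and $|Z|=O(p^n)$. Hadamard's inequality gives $\log|\det A|=O(n|Z|)$, and therefore $v(\det A)=O(n|Z|)$. Finally, $(\det A)^2$ is the discriminant of the sublattice of $\T_Z$ spanned by the $T_{r_j}$. This sublattice thus has colength at most $v(\det A)$ in $\wt\T_Z$.
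\end{proof}

For a quotient lattice $W$ of level $m$, put $\wt L(W):=\wt\T_{2m}\cdot L(W)\subset L(W)[1/p]$. This makes sense by (E1).

\begin{prop}\label{split}
We have $\len\big(\wt L(W)/L(W)\big)=O(mp^{3m})$.
\end{prop}

\begin{proof}
Since $L_m$ surjects onto $L(W)$, we may assume $L(W)=L_m$. Let $B=(\wt\T_{2m})_\OO$, a finite product of discrete valuation rings. Put $L=(L_m)_\OO$ and $\wt L=BL$. Let $Z_i$ be the set of eigensystems of multiplicity at least $i$ in $L_m$. It is Galois-stable by (E1), and $\sum_i|Z_i|=\rank L_m=O(p^{3m})$.

For each maximal ideal $\mathfrak n$ of $B$ in the support of $\wt L$, the map $L/pL\to\wt L/\mathfrak n\wt L$ is nonzero. As $\kappa$ is infinite, some $y\in L$ has nonzero image under all these maps. Then $By$ is a direct summand of $\wt L$, isomorphic to $(\wt\T_{Z_1})_\OO$. Let $L'$ be the image of $L$ in $\wt L':=\wt L/By$. We have an exact sequence
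$$(\wt\T_{Z_1}/\T_{Z_1})_\OO\to\wt L/L\to\wt L'/L'\to0.$$
The lattice $L'$ is $\T$-stable, it generates $\wt L'$ over $B$, and its nonzero multiplicities have dropped by one. Repeating the argument and using Lemma \ref{disc},
\[\len(\wt L/L)\leq\sum_i\len(\wt\T_{Z_i}/\T_{Z_i})=O\Big(m\sum_i|Z_i|\Big).\qedhere\]
\end{proof}

\section{Sums of valuations}\label{sec4}

Let $\phi$ be a function on $\X$, and let $W$ be a quotient lattice or a finite-dimensional smooth representation of $G$ over $\Qpb$. We write
$$\Sigma(\phi,W):=\sum_\lm\phi(v\circ\lm),$$
where $\lm$ runs with multiplicity over the eigensystems of $(M\ot_\Lm W)[1/p]$. We first compare these sums with integrals against $\mu_n$, and then estimate them.

\subsection{Comparison}

The \emph{level} of an irreducible smooth representation of $G$ is the least $j$ such that $K_j$ acts trivially.

\begin{lemm}\label{types}
An irreducible smooth representation $\tau$ of $G$ over $\Qpb$ of level $j\geq4$ satisfies $\dim\tau\geq p^{j-2}$ and $\dim\tau^D\leq2$.
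\end{lemm}

\begin{proof}
Let $\eta=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The conjugates of $\eta^{p^{j-2}}$ topologically generate the principal congruence subgroup of level $p^{j-2}$ of $\mathrm{SL}_2(\Z_p)$. The image of that group in $G$ contains $K_{j-1}$. So $\eta$ has an eigenvalue on $\tau$ of order at least $p^{j-1}$. Conjugation by $D$ shows that all roots of unity of the same order occur. This gives the first bound.

Choose an irreducible smooth representation $\pi$ of $\mathrm{PGL}_2(\Q_p)$ containing $\tau$. It is infinite-dimensional, of conductor $p^c$, say. Casselman's theorem \cite{Cas} states that $\dim\pi^{K_0(p^n)}=\max(0,n-c+1)$. Since $U_{2j}=DK_j$, the space $\tau^D$ embeds in $\pi^{U_{2j}}/\pi^{U_{2j-2}}$, which has dimension at most two.
\end{proof}

\begin{prop}\label{transfer}
Let $A\geq1$ and $\beta\in\R$, and let $\phi$ be a real function on $\X$, with $|\phi|,|\beta|\leq A$. Suppose that for every $m$ and every quotient lattice $W$ of level $m$,
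$$\Sigma(\phi,W)\leq\beta w+A\,m^{1/2}p^{5m/2}.$$
Then $h>0$ and $\int\phi\,d\mu_n\leq\beta/h+O(A\,n^{1/2}p^{-n/4})$.
\end{prop}

\begin{proof}
Put $E(\tau):=\Sigma(\phi,\tau)-\beta\dim\tau$. It is invariant under $\mathrm{Gal}(\Qpb/\Q_p)$, because conjugate eigensystems define the same point of $\X$. Let $\mathcal T_j$ be the set of irreducible $\tau$ of level $j$ with $E(\tau)>0$. As this set is Galois-stable, the image of $\Z_p[G/K_j]$ in $\prod_{\tau\in\mathcal T_j}\mathrm{End}(\tau)$ is a quotient lattice $W$ with $W\ot\Qpb=\bigoplus_{\tau\in\mathcal T_j}\tau^{\dim\tau}$. The hypothesis and Lemma \ref{types} give, for $j\geq4$,
$$p^{j-2}\sum_{\tau\in\mathcal T_j}E(\tau)\leq\sum_{\tau\in\mathcal T_j}\dim\tau\cdot E(\tau)\leq A\,j^{1/2}p^{5j/2}.$$

The constituents of $W_n$ have level at most $\lceil n/2\rceil$. The multiplicity of $\tau$ is $\dim\tau^{U_n}\leq\dim\tau^D$. The finitely many $\tau$ of level less than $4$ contribute $O(A)$. Summing over $j$,
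$$\Sigma(\phi,W_n)\leq\beta\dim W_n+O(A\,n^{1/2}p^{3n/4}).$$
The group $\Gamma_0(Np^n)$ has $O(p^{n/2})$ cusps. So by (E2) the left-hand side is $2\dim S_n\int\phi\,d\mu_n+O(Ap^{n/2})$.

By Lemma \ref{ranks}, all this applies to $\phi=\pm1$ and $\beta=\pm h$. It gives $2\dim S_n=h\dim W_n+O(n^{1/2}p^{3n/4})$. As $\dim S_n\asymp p^n$, we have $h>0$, and the result follows on dividing.
\end{proof}

\subsection{Computation}

Let $W$ be a quotient lattice of level $m$, and put $L=L(W)_\OO$ and $\wt L=\wt L(W)_\OO$. Sums over $\lm$ are over the eigensystems of $L(W)$, with multiplicity.

The module $\wt L$ is a direct sum of discrete valuation rings, on each of which $\T_\OO$ acts through an eigensystem. So, for $b\in\T_\OO$ and an integer $s\geq1$, Proposition \ref{split} gives
\begin{equation}\label{key}
\sum_\lm\min\big(v(\lm(b)),s\big)=\len\wt L/(b,p^s)\wt L\leq\len L/(b,p^s)L+O(mp^{3m}).
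\end{equation}
The implied constant is independent of $b$ and $s$. This allows us to apply \eqref{key} to high powers of a given element.

\begin{prop}\label{ideal}
Let $I\subset\T$ be an ideal containing a power of $p$. There is a number $\beta(I)\in\frac1g\Z$, with $\beta(I)\geq\rk(M/(p,I)M)$, such that for all $m$ and $W$,
$$\sum_\lm v(\lm(I))=\beta(I)\,w+O_I(m^{1/2}p^{5m/2}).$$
\end{prop}

\begin{proof}
Choose generators $a_0=p^{s_0},a_1,\dots,a_d$ of $I$, with $s_0\geq1$, and put $b=\sum a_iu^i\in\T_\OO$. Then $v(\lm(b))=v(\lm(I))\leq s_0$. So the sum to be estimated is
$$v(\det(b\mid L))=\len L/bL\leq s_0\rank L.$$

Let $P=M_\OO/bM_\OO$ and $\beta_j=\rk(p^jP/p^{j+1}P)$. By \eqref{harris} and Lemma \ref{ranks}, for each fixed $j$,
\begin{equation}\label{trunc}
\len L/(b,p^j)L=(\beta_0+\dots+\beta_{j-1})\,w+O_{I,j}(p^{2m}).
\end{equation}
Taking $W=\Z_p[G/K_m]$ and $m\to\infty$, we find $\sum_j\beta_j\leq s_0h$. As $\beta_j\in\frac1g\Z_{\geq0}$, there is a $j_0$ such that $\beta_j=0$ for all $j\geq j_0$. Put $\beta(I):=\sum_j\beta_j$. Then $\beta(I)\geq\beta_0\geq\rk(M/(p,I)M)$. The case $j=j_0$ of \eqref{trunc} gives the required lower bound for $\len L/bL$.

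We turn to the upper bound. The module $p^{j_0}(L/bL)$ is a quotient of $(p^{j_0}P)\ot_\Lm W$. Since $\beta_{j_0}=0$, it has $O_I(p^{2m})$ generators by \eqref{harris}. Together with \eqref{trunc}, this gives
$$\len L/(b,p^s)L\leq\beta(I)\,w+O_I(sp^{2m})$$
uniformly in $s\geq1$. The module $L/(b^r,p^s)L$ has a filtration by $r$ quotients of $L/(b,p^s)L$. Apply \eqref{key} to $b^r$ with $s=rs_0$, and divide by $r$:
$$\sum_\lm v(\lm(I))\leq\beta(I)\,w+O_I\big(rp^{2m}+mp^{3m}/r\big).$$
It remains to take $r=\lceil(mp^m)^{1/2}\rceil$.
\end{proof}

For $a\in\T$, the numbers $\rk(M/(p,a^r)M)\in\frac1g\Z$ increase with $r$ and are bounded by $h$. They are therefore constant for $r\geq r_0$, say. Denote their final value by $\alpha(a)$.

\begin{prop}\label{tail}
For $a\in\T$, uniformly in $m$, $W$ and $0<t\leq1$,
$$\#\{\lm:v(\lm(a))\geq t\}\leq\alpha(a)\,w+O_a\big((m/t)^{1/2}p^{5m/2}\big),$$
where eigensystems are counted with multiplicity.
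\end{prop}

\begin{proof}
Put $\overline M=(M/pM)\ot_\Lm W$ and $d_r=\dim_{\F_p}\overline M/a^r\overline M$. By \eqref{harris}, both $d_{r_0}$ and $d_{r_0+1}$ equal $\alpha(a)w+O_a(p^{2m})$. The differences $d_{r+1}-d_r=\dim a^r\overline M/a^{r+1}\overline M$ are non-increasing. Hence $d_r\leq\alpha(a)w+O_a(rp^{2m})$ for all $r\geq1$.

We have $\len L/(a^r,p^s)L\leq s\,d_r$. Apply \eqref{key} to $a^r$ with $r=\lceil s/t\rceil$, and divide by $s$:
$$\#\{\lm:v(\lm(a))\geq t\}\leq\alpha(a)\,w+O_a\big(sp^{2m}/t+mp^{3m}/s\big).$$
If $mtp^m\geq1$, take $s=\lceil(mtp^m)^{1/2}\rceil$. Otherwise $(m/t)^{1/2}p^{5m/2}\geq p^{3m}$, and the statement is trivial.
\end{proof}

\subsection{Conclusion}\label{concl}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $e=gh$. Part (1), with $c(I)=\beta(I)/h$, follows from Proposition \ref{ideal} and from Proposition \ref{transfer} applied to $\phi(x)=\pm v_x(I)$.

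Likewise, Propositions \ref{tail} and \ref{transfer} give part (2) with $\alpha(a)/h$ in place of $\nu(a)$. We check that these two numbers agree. The inequality for $\beta(I)$ in Proposition \ref{ideal} gives $\nu(a)\geq\alpha(a)/h$. Conversely,
$$\int\min(1,r\,v_x(a))\,d\mu_n\leq rt+\mu_n\{x:v_x(a)\geq t\}.$$
Letting $n\to\infty$ and then $t\to0$, we get $c((p,a^r))\leq\alpha(a)/h$ for every $r$.

For (3), suppose $\alpha(a)=h$. Then $a^{r_0}(M/pM)$ has rank zero, so it vanishes by Lemma \ref{torsfree}. Thus $a^{r_0}L_m\subset pL_m$ for all $m$. By (E2), every eigenform $f$ then satisfies $v(\lm_f(a))\geq1/r_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{centre}]
We first bound $v(\lm(\fr))$ from below. Let $J$ be the maximal ideal of $\Z_p[[K]]$. The $\T$-module $M/MJ$ is finite, so $\fr^cM\subset MJ$ for some $c\geq1$. Hence $\fr^{cj}M\subset MJ^j$ for all $j$. The ideal $J^{3p^m}$ vanishes in $\F_p[K/K_m]$, since each $(\sigma_i-1)^{p^m}$ does. Therefore $\fr^{3cp^m}L_m\subset pL_m$. With $m=\lceil n/2\rceil$, every eigensystem of $S_n$ satisfies
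\begin{equation}\label{radical}
v(\lm(\fr))\geq(3cp^m)^{-1}.
\end{equation}

Let $Z$ be the set of eigensystems of $S_n$ with $v(\lm(\fq))>t$. It is stable under $\mathrm{Gal}(\Qpb/\Q_p)$, so the image $A$ of $\T$ in $\prod_{\lm\in Z}\Qpb$ has $\Z_p$-rank $|Z|$. The module $\wt A/A$ is a quotient of $\wt\T_n/\T_n$, of length $O(np^n)$ by Lemma \ref{disc}. For $s\geq1$, the image of $\T$ in $\wt A/p^s\wt A$ thus has length at least $s|Z|-O(np^n)$.

By \eqref{radical}, this image is a quotient of $\T/(\fq^{\lceil s/t\rceil}+\fr^{3csp^m})$. If $\fq$ has $d$ generators, $\T/\fq^{\lceil s/t\rceil}$ has a filtration by $O_{\fq,t}(s^d)$ cyclic $\T/\fq$-modules. As $\dim\T/\fq\leq1$, the length of $\T/(\fq+\fr^j)$ is $O_\fq(j)$. We conclude that
$$s|Z|=O_{\fq,t}\big(np^n+s^{d+1}p^{n/2}\big).$$
Taking $s=n^3$ gives $|Z|=O_{\fq,t}(p^n/n^2)$. Each eigensystem has multiplicity $O(n)$ in $S_n$, so $\mu_n\{x:v_x(\fq)>t\}=O_{\fq,t}(1/n)$.
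\end{proof}

By \S\ref{sec2}, this completes the proofs of Theorem \ref{thmA} and of its corollary.

\appendix

\section{Coinvariants of Iwasawa modules}

\subsection{The ring of fractions}

Ardakov and Brown \cite[Theorem A]{AB} proved that the Iwasawa algebra over $\F_p$ of a compact $p$-adic analytic group is a prime ring if and only if the group has no nontrivial finite normal subgroup. This applies to $G$. Indeed, a finite normal subgroup is centralised by an open, hence Zariski dense, subgroup of $\mathrm{PGL}_2$.

Put $\Omega'=\Omega\ot\kappa$ and $\Omega'_K=\Omega_K\ot\kappa$. These are central localisations of $\Omega[u]$ and $\Omega_K[u]$. So $\Omega'$ is a prime Noetherian ring and $\Omega'_K$ is a Noetherian domain. The ring $\Omega'$ is a crossed product of $\Omega'_K$ by the finite group $G/K$. Inverting the nonzero elements of $\Omega'_K$ in it gives a ring $Q'$, of dimension $g$ over the skew field of fractions of $\Omega'_K$. Being prime and Artinian, $Q'$ is simple. In particular, a finitely generated $Q'$-module is determined by its dimension over that skew field.

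\subsection{Lengths}

\begin{prop}\label{coinv}
Let $P$ be a finitely generated right $\Lm_\OO$-module killed by a power of $p$. Uniformly in the quotient lattice $W$ of level $m$ and rank $w$,
$$\len(P\ot_\Lm W)=w\cdot\rk P+O_P(p^{2m}),\qquad\len\mathrm{Tor}_1^{\Lm}(P,W)=O_P(p^{2m}).$$
\end{prop}

\begin{proof}
The pair of estimates is stable under extensions, so we may assume $pP=0$. As $W$ has no $p$-torsion, the Tor groups can then be computed over $\Omega'$, with $\overline W=W\ot\kappa$ in place of $W$.

Suppose first that $P=\Omega'/c\,\Omega'$, with $0\neq c\in\Omega'_K$. The two groups are the cokernel and the kernel of $c$ on $\overline W$, so they have the same dimension. The cokernel is a quotient of the cokernel on $\kappa[G/K_m]\cong\kappa[K/K_m]^g$. Passing to graded rings, its dimension is at most
$$g\cdot\dim\kappa[X_1,X_2,X_3]\big/\big(\mathrm{gr}\,c,\,X_1^{p^m},X_2^{p^m},X_3^{p^m}\big)\leq g\cdot\deg(\mathrm{gr}\,c)\cdot p^{2m}.$$
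The last inequality comes from counting the monomials not divisible by the leading monomial of $\mathrm{gr}\,c$.

Next, a torsion module $P$ is a quotient of a finite sum of modules of the previous kind. This bounds $P\ot W$. The kernel of the quotient map is again finitely generated and torsion, so the long exact sequence bounds $\mathrm{Tor}_1$.

In general, put $r=g\cdot\rk P$. The $Q'$-modules $P^g\ot Q'$ and $Q'^{\,r}$ have the same dimension, so they are isomorphic. Clearing denominators gives an exact sequence $0\to\Omega'^{\,r}\to P^g\to P'\to0$ with $P'$ torsion. Both estimates for $P$ follow from those for $P'$.
\end{proof}

\end{document}
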